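# Universal Testable Learning of Halfspaces with Optimal Error, with Extensions to Heavy-Tailed Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finding a halfspace whose error is close to the optimum, opt, is a basic task in classification. Efficient algorithms for it need assumptions on the distribution of the covariates, and several tester-learners have been designed to check those assumptions. With arbitrary labels, they either work for a single known target distribution or lose a constant factor in the error. Here we give a tester-learner that outputs a halfspace of error opt + ε in time $d^{\mathrm{poly}(1/\varepsilon)}$. It accepts every distribution with bounded Poincaré constant and bounded one-dimensional densities, and hence every log-concave distribution. The method moves the sample to nearby points with subgaussian moments, then branches on a semidefinite relaxation until a central limit theorem makes the relaxation tight. The guarantee extends to heavy-tailed models in which halfspaces have no good polynomial approximation of any degree.

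## 1 INTRODUCTION

Much recent work in learning theory concerns algorithms that check their own assumptions. The central example is agnostic learning of halfspaces. Given i.i.d. copies of $(X,Y)\in\mathbb R^d\times\{\pm1\}$ with arbitrary labels, one seeks a classifier of error at most $\mathrm{opt}+\varepsilon$, where opt is the least error of a halfspace. Efficient algorithms assume that the law of $X$, the *marginal*, is for instance Gaussian or log-concave (Kalai et al., 2008; Kane et al., 2013). Such assumptions are hard to verify, so Rubinfeld and Vasilyan (2023) introduced *tester-learners*, which may reject their input. A tester-learner must be *sound*: under any distribution, it rarely accepts and outputs a bad classifier. It must also be *complete*: it accepts a target marginal, whatever the labels.

Error $\mathrm{opt}+\varepsilon$ has been obtained by *moment matching*, for the Gaussian target (Rubinfeld and Vasilyan, 2023) and for any fixed strongly log-concave target (Gollakota et al., 2023a). For a fixed log-concave target, Diakonikolas et al. (2026) obtain error $\tilde O(\mathrm{opt})+\varepsilon$ in polynomial time. In practice the marginal is unknown. Gollakota et al. (2023b) therefore defined *universal* tester-learners, which accept a whole family of marginals. Their family consists of the distributions that satisfy a Poincaré inequality and mild density conditions. For halfspaces through the origin they achieve error $O(\mathrm{opt})+\varepsilon$, and $\mathrm{opt}+\varepsilon$ only under Massart noise.

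This leaves open whether a universal tester-learner can reach $\mathrm{opt}+\varepsilon$ with arbitrary labels. There are two obstacles. First, there are no target moments to match, yet the tester must rule out a hidden hyperplane with many points close to it. Published certificates of such anti-concentration need rotation invariance (Karmalkar et al., 2019), or near independence and quasi-polynomial time (Bakshi et al., 2024). Second, these marginals can have exponential tails, for which the degree bounds behind polynomial regression are at least exponential in $1/\varepsilon$.

Here we settle the question. Our tester-learner outputs a halfspace of error $\mathrm{opt}+\varepsilon$, competes with halfspaces of arbitrary bias, and runs in time $d^{\mathrm{poly}(1/\varepsilon)}$. It accepts the whole family of Gollakota et al. (2023b). A polynomial in the exponent is necessary for statistical query algorithms, which need $d^{\Omega(1/\varepsilon^2)}$ even for Gaussian marginals and without a tester (Diakonikolas et al., 2021).

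The analysis rests on a kernel operator adapted to the marginal: add Gaussian noise, then resample from the posterior. This is the proximal sampler of Lee et al. (2021), whose spectral gap was bounded by Chen et al. (2022). A spectral filter of this operator turns the data into a nearby subgaussian vector, by a discrete form of the forward–backward decomposition of Lyons and Zheng (1988). The operator also supplies an exchangeable pair in the sense of Stein (1986). With it we prove a central limit theorem for those solutions of a relaxation under which all bounded quadratic forms are concentrated. To reach such solutions we use an entropy potential, as in Barak et al. (2011) and Brandão and Harrow (2013).

We extend the result to unknown affine images of independent heavy-tailed coordinates. For such tails, even in one dimension, polynomials cannot approximate a halfspace to arbitrary accuracy (Bun and Steinke, 2015).

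Section 2 describes the algorithm and applies it to log-concave marginals. Section 3 treats heavy tails, and Section 4 states the guarantees. The proofs are in the Supplementary Material.

## 2 A UNIVERSAL TESTER-LEARNER FOR HALFSPACES

Let $(x_1,y_1),\dots,(x_n,y_n)$ be i.i.d. copies of $(X,Y)$, with $d\ge2$, and write $\operatorname{avg}_j=\frac1n\sum_j$. A halfspace is a classifier $\operatorname{sign}(w\cdot x-\theta)$; constants are allowed. The algorithm takes $\varepsilon\in(0,1/2)$ and bounds $\kappa,\Lambda\ge1$. Its parameters $T,\tau,\delta,s,m,M$ are fixed below.

A *pseudo-expectation* is a linear functional $\tilde E$ on polynomials in $w\in\mathbb R^d$ of degree at most $M$ such that
$$\tilde E1=1,\qquad \tilde Ef^2\ge0,\qquad \tilde E[(|w|^2-1)f]=0$$
whenever the degrees allow. Evaluation at a unit vector is an example. One can optimize over pseudo-expectations by a semidefinite program of size $d^{O(M)}$.

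First, we reject unless $\operatorname{avg}_jx_jx_j^\top\preceq2\kappa^2I$. We then look for points $z_1,\dots,z_n$ with
$$\operatorname{avg}_j(x_j-z_j)(x_j-z_j)^\top\preceq9\tau^2I,\qquad \sup_{\tilde E}\ \operatorname{avg}_j\tilde E(w\cdot z_j)^M\le(2s\sqrt M)^M,\tag{1}$$
and reject if there are none. These constraints are convex in the $z_j$ and have a semidefinite separation oracle.

Next we define a surrogate loss. Put $a=\varepsilon/\kappa$ and $b=\kappa/\varepsilon$. Extend the indicator of $[-3b,-a/2]$ with period $6b$, and convolve it with a Fejér kernel of order $O(\kappa^2/\varepsilon^3)$. This gives a trigonometric polynomial $\ell(t)=\sum_\omega\alpha_\omega e^{\mathrm i\omega t}$ with
$$0\le\ell\le1,\qquad \ell\le\varepsilon\text{ on }[0,2b],\qquad \ell\ge1-\varepsilon\text{ on }[-2b,-a].\tag{2}$$
Let $p_\omega$ be the Taylor polynomial of $e^{\mathrm i\omega t}$ of degree $m$. Our proxy for $\operatorname{avg}_j\ell(y_j(w\cdot x_j-\theta))$ is the real polynomial
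$$F_\theta(w)=\operatorname{avg}_j\sum_\omega\alpha_\omega e^{-\mathrm i\omega y_j\theta}\,p_{\omega y_j}(w\cdot z_j).\tag{3}$$

Let $\bar w=(1,w)/\sqrt2$. We call $\tilde E$ *balanced* if
$$\widetilde{\operatorname{Var}}(\bar w^\top A\bar w)\le\delta^2\quad\text{for all symmetric }A\text{ with }\|A\|\le1.\tag{4}$$
Here $\widetilde{\operatorname{Var}}f=\tilde Ef^2-(\tilde Ef)^2$, and $\|\cdot\|$ is the operator norm.

Naor et al. (2014) give a polynomial-time algorithm that maximizes any bilinear form over pairs of orthogonal matrices to within an absolute factor $c_0\in(0,1]$. Apply it to the pseudo-covariance of $\bar w^\top A\bar w$ and $\bar w^\top A'\bar w$, and symmetrize the better of the two outputs. By Cauchy–Schwarz, this gives an $A$ whose variance in (4) is at least $c_0$ times the maximum. Put $\delta_0=\sqrt{c_0}\,\delta$.

For a threshold $\theta$ and a level $\nu$ we search a tree. Each node is a convex set of pseudo-expectations, and the root is $\{\tilde E:\tilde EF_\theta\le\nu\}$. Empty nodes are discarded. At any other node:

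1. Find the $\tilde E$ that maximizes $-\operatorname{tr}\rho\log\rho$, where $\rho=\tilde E[(\bar w\bar w^\top)^{\otimes2}]$.
2. Compute $A$ as above. If its variance is at most $\delta_0^2$, then $\tilde E$ is balanced; the search *succeeds* and returns $\tilde E$.
3. Otherwise, for each $\beta\in\delta_0\mathbb Z\cap[-2,2]$, create a child with the additional constraint that $(\bar w^\top A\bar w-\beta)^2$ has pseudo-expectation at most $\delta_0^2/2$.

We run the search for all $\theta\in\tau\mathbb Z\cap[-b,b]$ and $\nu\in\varepsilon\mathbb Z\cap[0,6]$. Let $\nu^*$ be the least level at which some search succeeds, and let $u=\tilde Ew$ for the $\tilde E$ it returns. Our classifier is
$$\hat h(x)=\operatorname{sign}(u\cdot x-\hat\theta),$$
where $\hat\theta$ minimizes the empirical error. We accept if that error is at most $\nu^*+C_1\varepsilon$, where $C_1$ is the absolute constant of Lemma 10.

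**Choice of Parameters.** Take $T=O(\kappa^2/\varepsilon^3)$ at least as large as $\kappa^2/\varepsilon^3$, $\max|\omega|$ and $\sum|\alpha_\omega|$. Then $\ell$ is $T^2$-Lipschitz. Let $N$ be the least perfect square above $(2\Lambda T)^c$, for a large absolute constant $c$, and set
$$\tau=\varepsilon/T^2,\qquad \gamma=N^{-2},\qquad \delta=\gamma^2,\qquad J=\lceil2\Lambda\gamma^{-2}\log(\Lambda/\delta)\rceil,$$
$$s=2\gamma J,\qquad m=\lceil(50sT)^2\rceil,\qquad M=4(m+1).$$
These numbers and their reciprocals are at most $\mathrm{poly}(\kappa\Lambda/\varepsilon)$. The convex programs are solved by the ellipsoid method. The feasible points used in our proofs satisfy (1) and the node constraints with slack, so we suppress the exponentially small numerical errors.

### 2.1 Application: Unknown Poincaré and Log-Concave Marginals

A random vector $V$ is *$\Lambda$-Poincaré* if $\operatorname{Var}f(V)\le\Lambda E|\nabla f(V)|^2$ for all smooth $f$. Consider the invertible affine images of $\Lambda$-Poincaré vectors whose unit projections have densities at most $\kappa$. This family contains that of Gollakota et al. (2023b). To handle the unknown affine map, we first center and whiten the data using a separate sample.

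For absolute constants $\kappa$ and $\Lambda$, the family contains every log-concave density. Indeed, the unit projections of an isotropic log-concave vector have densities at most 1 (Lovász and Vempala, 2007). Its Poincaré constant is bounded by an absolute constant; this is the Kannan–Lovász–Simonovits conjecture, now a theorem (Bizeul et al., 2026, Theorem 1.1). We use that theorem only for this inclusion.

## 3 EXTENSION: HEAVY-TAILED MARGINALS

The algorithm evaluates high-degree polynomials only at the points $z_j$. It is therefore enough for $X$ to be close, in each direction, to a Poincaré vector.

Suppose that $X$ has independent centered coordinates with $EX_i^4\le\kappa^4$. Given $t\in(0,1)$, put $B=3\kappa^2/t$ and $\pi_0=t^2/(9B^2)$. Replace $X_i$ by a fresh uniform draw from $[-B,B]$ if $|X_i|>B$, or if an independent coin with probability $\pi_0$ lands heads. Call the result $V_i$. Then
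$$E(X_i-V_i)^2\le4\kappa^4/B^2+4B^2\pi_0\le t^2.$$
The law of $V_i$ is supported on $[-B,B]$ and dominates $\pi_0/(2B)$ times Lebesgue measure there. Hence
$$\operatorname{Var}f(V_i)\le2B\int_{-B}^Bf'^2\le(4B^2/\pi_0)\,Ef'(V_i)^2.$$
Now center each $V_i$. The Poincaré inequality tensorizes, so $V$ is $O(\kappa^8/t^6)$-Poincaré. By independence, $E(v\cdot(X-V))^2\le t^2$ for every unit vector $v$.

**Remarks.** The vector $V$ appears only in the analysis, and the algorithm need not know the basis in which the coordinates are independent. The coordinates may have densities proportional to $e^{-|t|^{0.99}}$, the example of Bun and Steinke (2015). They may also have infinite fifth moments.

## 4 THEORY

We now state the guarantees. Soundness needs no assumptions. For completeness we use the following two.

**Assumption 1.** For every unit vector $v$, $E(v\cdot X)^4\le\kappa^4$ and $v\cdot X$ has a density bounded by $\kappa$.

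**Assumption 2.** $X$ can be coupled with a centered $\Lambda$-Poincaré vector $V$ so that $E(v\cdot(X-V))^2\le\tau^2$ for every unit vector $v$.

Assumption 1 lets us pass between the surrogate loss and the classification error. In Assumption 2 the tolerance $\tau$ does not depend on $\Lambda$, which is what permits the construction of Section 3.

**Theorem 1.** *The algorithm of Section 2 uses $d^{\mathrm{poly}(\kappa\Lambda/\varepsilon)}$ samples and time.*

*(i) For every law of $(X,Y)$, with probability at least 0.99 it either rejects or outputs a halfspace of error at most $\mathrm{opt}+O(\varepsilon)$. The implied constant is absolute.*

*(ii) Under Assumptions 1 and 2, with arbitrary labels, it accepts with probability at least 0.99.*

Rescaling $\varepsilon$ and whitening give the universal tester-learner.

**Corollary 1.** *There is a tester-learner for halfspaces with error $\mathrm{opt}+\varepsilon$, failure probability 0.1 and running time $d^{\mathrm{poly}(\kappa\Lambda/\varepsilon)}$ that accepts every invertible affine image of*

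*(a) a $\Lambda$-Poincaré vector whose unit projections have densities at most $\kappa$;*

*(b) a vector with independent, centered, unit-variance coordinates that have fourth moments at most $\kappa^4$ and densities at most $\kappa$.*

*In particular, one algorithm with running time $d^{\mathrm{poly}(1/\varepsilon)}$ accepts all log-concave densities.*

The degree of the polynomial in the exponent is large, and we have not optimized it. The main step in the proof is the next result, in which $G$ is a standard Gaussian vector.

**Theorem 2.** *Let $V$ be centered and $\Lambda$-Poincaré, with covariance $\Gamma$. There is a vector $Z=Z(V)$ with the following properties.*

*(i) $E(v\cdot(V-Z))^2\le\delta^2$ for all unit $v$, and $E\varphi(Z)\le E\varphi(sG)$ for all convex $\varphi$.*

*(ii) Let $\tilde E$ be balanced, with mean $u$ and covariance $\Sigma$, and put $\sigma^2=\operatorname{tr}(\Sigma\Gamma)$. For $|\omega|\le T$,*
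$$E\left|\tilde Ep_\omega(w\cdot Z)-e^{\mathrm i\omega u\cdot Z-\omega^2\sigma^2/2}\right|\le\varepsilon/T.$$

Under a balanced solution, then, $w\cdot Z$ behaves like $u\cdot Z$ plus independent Gaussian noise. This is a halfspace with a random threshold, and it puts little mass near its boundary. So the value of the relaxation is nearly attained by the classification error of an actual halfspace.

## 5 CONCLUSION

Halfspaces can be learned with certified optimal error over all Poincaré marginals with bounded one-dimensional densities. This includes all log-concave marginals, and the same algorithm handles some heavy-tailed ones. We do not know whether the exponent can be reduced to $\tilde O(1/\varepsilon^2)$ for the whole Poincaré family.

## Supplementary Material

**Pseudo-Expectations and Taylor Polynomials**

Fix a pseudo-expectation $\tilde E$ and extend it complex-linearly. Define
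$$u=\tilde Ew,\qquad r=w-u,\qquad \Sigma=\tilde Err^\top,$$
so that $|u|^2+\operatorname{tr}\Sigma=1$. For a polynomial $f$ in $w$ with random coefficients, write $\mathbb Ef=E\tilde Ef$ and $\|f\|_k=(\mathbb E|f|^k)^{1/k}$ for $k=2,4$. We use the following standard facts, always within degree $M$.

- Cauchy–Schwarz holds for $\tilde E$ and $\mathbb E$. Hence $\|\cdot\|_2$ is a seminorm, $\|fg\|_2\le\|f\|_4\|g\|_4$, and monomials have pseudo-expectation in $[-1,1]$.
- Nonnegative univariate polynomials and nonnegative quadratic forms are sums of squares. The corresponding inequalities hold under $\tilde E$, also after multiplication by a square.
- The same is true of $|r|^2\le4$, since $4-|r|^2=|w+u|^2+2(1-|u|^2)+2(1-|w|^2)$.
- For even $k$, the map $x\mapsto\tilde E(w\cdot x)^k$ is convex, because its second derivatives are pseudo-expectations of squares. The same holds with $r$ in place of $w$. This is the observation behind the Gaussian comparison of Diakonikolas et al. (2025).

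We write $\lesssim$ for inequality up to a factor $(2\Lambda T)^{O(1)}$, with an absolute exponent that does not depend on $c$. Call a random vector $x$ *tame* if $\mathbb E(w\cdot x)^M\le(2s\sqrt M)^M$. Convex combinations of tame vectors are tame.

Let $p=p_\omega$ with $|\omega|\le T$. For $0\le l\le3$ put $e_l(t)=T^l(Tt)^{m+1-l}/(m+1-l)!$. Taylor's theorem gives
$$|p^{(l)}(t)-(\mathrm i\omega)^le^{\mathrm i\omega t}|\le|e_l(t)|,\qquad |p^{(l)}(t)|^2\le2T^{2l}+2e_l(t)^2.\tag{5}$$

**Lemma 1.** *Let $x$ be tame, let $t$ be $w\cdot x$ or $r\cdot x$, and let $l\le3$. Then $\|e_l(t)\|_4\le\delta$ and $\|p^{(l)}(t)\|_4\le2T^l$. For every real random polynomial $f$ of degree at most 2,*
$$\|p^{(l)}(t)f\|_2\lesssim\|f\|_2+\delta\|f\|_4.$$

*Proof.* The tangent line inequality for the $M$th power gives $(u\cdot x)^M\le\tilde E(w\cdot x)^M$. Hence in both cases $\mathbb Et^M\le D^M$, where $D=4s\sqrt M$. Put $k=m+1-l$. From $t^{4k}\le D^{4k}+D^{4k-M}t^M$ we get
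$$\|e_l(t)\|_4\le2T^3(eTD/k)^k\le2T^3\,2^{-k}\le\delta,$$
by the choice of $m$ and $s\ge1/\gamma$. The other claims follow from (5) and Cauchy–Schwarz. ∎

**The Resampling Operator**

Let $V$ be as in Theorem 2 and let $G$ be independent of $V$. Given $V+\gamma G$, draw $V'$ independently from the conditional law of $V$, and define $G'$ by
$$V+\gamma G=V'+\gamma G'.\tag{6}$$
The pairs $(V,G)$ and $(V',G')$ are exchangeable. In particular, $G'$ is standard Gaussian.

The operator $Kf(V)=E[f(V')\mid V]$ is self-adjoint and positive semidefinite on $L^2$. On centered functions,
$$\|K\|\le(1+\gamma^2/\Lambda)^{-1}\tag{7}$$
(Chen et al., 2022). We recall the reason. Let $f_t(V+\sqrt tG)=E[f(V)\mid V+\sqrt tG]$. Then $\frac d{dt}Ef_t^2=-E|\nabla f_t|^2\le-Ef_t^2/(\Lambda+t)$, because $V+\sqrt tG$ is $(\Lambda+t)$-Poincaré. Finally, $Ef_{\gamma^2}^2=\langle f,Kf\rangle$.

Apply $K$ coordinatewise to the identity map, and define
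$$R=K^J\mathrm{id}(V),\qquad Z=V-R,\qquad \zeta=\sum_{j<J}K^j\mathrm{id}(V),\qquad \xi=\zeta-\zeta'.$$
A prime denotes the same function evaluated at $V'$.

**Lemma 2.** *Theorem 2(i) holds. Moreover, $E[\xi\mid V]=Z$ and $E\xi\xi^\top\preceq4\Lambda^2\gamma^{-2}I$. For every $f\in L^2$,*
$$\operatorname{Var}f(V)\le\Lambda\gamma^{-2}E|f(V)-f(V')|^2.\tag{8}$$

*Proof.* Let $v$ be a unit vector. Since $\Gamma\preceq\Lambda I$, (7) gives $E(v\cdot R)^2\le\Lambda e^{-\gamma^2J/\Lambda}\le\delta^2$.

Run the stationary chain $V_0=V,V_1,\dots,V_J$ with transition operator $K$. By (6), $V_0-V_J=\gamma\sum_{j<J}(G_j'-G_j)$. This is an average of $2J$ vectors, each distributed as $sG$. As $Z=E[V_0-V_J\mid V_0]$, Jensen's inequality gives $E\varphi(Z)\le E\varphi(sG)$.

Next, $E[\xi\mid V]=(I-K)\zeta=Z$, so $E(v\cdot\xi)^2=2E[(v\cdot\zeta)(v\cdot Z)]$. The two factors have $L^2$ norms at most $2\Lambda^{3/2}/\gamma^2$ and $\Lambda^{1/2}$. Finally,
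$$E|f(V)-f(V')|^2=2\langle f,(I-K)f\rangle\ge\gamma^2\Lambda^{-1}\operatorname{Var}f(V).\qquad∎$$

**Lemma 3.** *Let $\|B\|,\|B'\|\le1$. Then $BZ+\gamma B'G$ is tame. If $A$ is a symmetric matrix whose entries are fixed quadratic polynomials in $w$, then*
$$\|V^\top AV-\operatorname{tr}A\Gamma\|_2^2\le4\Lambda^2\,\tilde E\|A\|_{HS}^2.\tag{9}$$
*For $x\in\{V,R,Z\}$, we have $\|r\cdot Bx\|_4^4\lesssim\tilde E|B^\top r|^4$.*

*Proof.* By Lemma 2 and convexity,
$$\mathbb E(w\cdot BZ)^M\le s^M(M-1)!!\,\tilde E|B^\top w|^M\le(s\sqrt M)^M.$$
The same bound holds for $\gamma B'G$, and tameness follows by convexity.

For a numerical symmetric $A$, the Poincaré inequality gives $\operatorname{Var}(V^\top AV)\le4\Lambda^2\|A\|_{HS}^2$. This compares two quadratic forms in the entries of $A$, so it implies (9), as in Kothari and Steinhardt (2017). Taking $A=B^\top rr^\top B$ proves the last claim for $V$. Jensen's inequality extends it to $R$, and then it holds for $Z=V-R$. ∎

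**Lemma 4.** *For $q\in\{p,p'\}$ and any orthogonal projection $P$,*
$$q(r\cdot PZ)-q(r\cdot PZ')=-\gamma q'(r\cdot PZ)(r\cdot PG)+\gamma q'(r\cdot PZ')(r\cdot PG')+\mathcal R,$$
*where $\|\mathcal R\|_2\lesssim\gamma^2$.*

*Proof.* Move along straight segments from $Z$ to $Z+\gamma G$, then to $Z'+\gamma G'$, then to $Z'$. The image under $P$ of each point on the way is tame.

On the first and last segments, use Taylor's formula to first order with integral remainder. Since $\|(r\cdot PG)^2\|_4\lesssim1$, Lemma 1 bounds the remainders by $\lesssim\gamma^2$.

By (6), the displacement on the middle segment is $R-R'$. Lemmas 1–3 bound the change there by
$$\lesssim\|r\cdot P(R-R')\|_2+\delta\|r\cdot P(R-R')\|_4\lesssim\delta=\gamma^2.\qquad∎$$

**The Central Limit Theorem**

In this part $\tilde E$ is balanced. Linear forms in $w$ and quadratic forms in $r$ are quadratic forms in $\bar w$. So (4) gives
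$$\|\Sigma\|\le\delta^2,\qquad \widetilde{\operatorname{Var}}(r^\top Ar)\le16\delta^2\|A\|^2\quad\text{for every matrix }A.\tag{10}$$
We begin with the variance of $f(V)=\tilde Ep(r\cdot Z)$.

**Lemma 5.** $\operatorname{Var}f(V)\lesssim\gamma^2$.

*Proof.* Apply $\tilde E$ to Lemma 4 with $q=p$ and $P=I$. Since $G$ is independent of $V$,
$$E|f(V)-f(V')|^2\lesssim\gamma^2E\big|\tilde E[p'(r\cdot Z)r]\big|^2+\gamma^4\le\gamma^2\|\Sigma\|\,\|p'(r\cdot Z)\|_2^2+\gamma^4\lesssim\gamma^4.$$
Now use (8). ∎

To find the mean of $f(V)$, order the eigenvalues of $\Sigma$ as $\lambda_1\le\dots\le\lambda_d$. By (10) they split into $N$ consecutive groups, possibly empty, each with sum at most $2/N$. Let $\Delta_0,\dots,\Delta_{N-1}$ project onto the corresponding eigenvectors, and put
$$P_k=\sum_{j<k}\Delta_j,\qquad S_k=r\cdot P_kZ,\qquad D_k=r\cdot\Delta_kZ,\qquad \sigma_k^2=\operatorname{tr}(\Sigma\Delta_k\Gamma\Delta_k).$$
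Then $\sum_k\sigma_k^2=\sigma^2$ and $\sigma_k^2\lesssim1/N$. By (10) and Lemma 3, for $j<k$,
$$\tilde E|(P_k-P_j)r|^4\lesssim\Big(\frac{k-j}N\Big)^2,\qquad \|S_k-S_j\|_4\lesssim\Big(\frac{k-j}N\Big)^{1/2}.\tag{11}$$

The next lemma says that the $D_k$ behave like martingale differences. It is where the order of the eigenvalues matters.

**Lemma 6.** $|\mathbb E[p'(S_k)D_k]|\lesssim\gamma$.

*Proof.* Write $P=P_k$ and $\Delta=\Delta_k$. We have $E[\xi\mid V]=Z$, and $\xi$ changes sign when the two pairs are exchanged. Hence
$$\mathbb E[p'(S_k)D_k]=\tfrac12\mathbb E\big[(p'(r\cdot PZ)-p'(r\cdot PZ'))\,(r\cdot\Delta\xi)\big].$$
Insert Lemma 4. The remainder contributes $\lesssim\gamma^2\|r\cdot\Delta\xi\|_2\lesssim\gamma$. The other two terms contribute equally, for a total of
$$-\gamma\,\mathbb E[p''(S_k)(r\cdot PG)(r\cdot\Delta\xi)].$$
Let $h$ be the real or imaginary part of $p''(S_k)$, and let $H=\tilde E[hrr^\top]$, a function of $V$. We must bound $\gamma E[\xi^\top\Delta HPG]$.

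Work in the eigenbasis of $\Sigma$. If $\lambda_i=0$, row $i$ of $H$ vanishes by Cauchy–Schwarz. Thus $L=\Sigma^{+}\Delta HP$, with $\Sigma^+$ the pseudoinverse, satisfies $\Sigma L=\Delta HP$. Put $Q=\|\Sigma^{1/2}L\|_{HS}^2$. Since $G$ is independent of $V$, Lemma 2 gives
$$\gamma\,|E[\xi^\top\Sigma LG]|\le\gamma(E\xi^\top\Sigma\xi)^{1/2}(EQ)^{1/2}\le2\Lambda(EQ)^{1/2}.$$
It remains to show that $EQ\lesssim\delta=\gamma^2$.

Fix $V$. Whenever $L_{ij}\ne0$ we have $\lambda_j\le\lambda_i$, so
$$\operatorname{tr}(\Sigma L^\top L)=\sum_{i,j}\lambda_jL_{ij}^2\le Q.$$
Let $\Pi$ project onto the eigenvectors of $L^\top L$ with eigenvalue above $4T^4$. Then
$$\Pi=P\Pi P,\qquad \operatorname{tr}(\Sigma\Pi)\le Q/(4T^4),\qquad \|L(I-\Pi)\|\le2T^2.$$
Any matrix $L'=\Delta L'P$ satisfies $\tilde E[h\,r^\top L'r]=\langle\Sigma L,L'\rangle_{HS}$. Hence $Q=Q_1+Q_2$, where
$$Q_1=\tilde E[h\,r^\top L(I-\Pi)r],\qquad Q_2=\tilde E[h\,r^\top L\Pi r]=\tilde E|\Pi L^\top r|^2.$$

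The quadratic form in $Q_1$ has pseudo-mean zero, because $P\Sigma\Delta=0$. So (10) gives $Q_1\le8T^2\delta(\tilde Eh^2)^{1/2}$.

Cauchy–Schwarz gives $Q_2\le Q_2^{1/2}(\tilde E[h^2|\Pi r|^2])^{1/2}$. Therefore, by (5) and $|\Pi r|^2\le4$,
$$Q_2\le2T^4\operatorname{tr}(\Sigma\Pi)+8\tilde Ee_2(S_k)^2\le Q/2+8\tilde Ee_2(S_k)^2.$$
Absorb $Q/2$, take expectations and apply Lemma 1. ∎

We turn to the second-order terms.

**Lemma 7.** *For every $k\le N$, we have $\big|\sum_{j<k}\mathbb E[p(S_j)(D_j^2-\sigma_j^2)]\big|\lesssim N^{-1/4}$.*

*Proof.* Split the sum into at most $\sqrt N$ blocks, each of at most $\sqrt N$ consecutive indices. It suffices to bound each block by $\lesssim N^{-3/4}$.

Let $j_0$ be the first index of a block. By Lemma 1 and (11), $\|p(S_j)-p(S_{j_0})\|_2\lesssim N^{-1/4}$ and $\|D_j^2-\sigma_j^2\|_2\lesssim1/N$. So replacing $p(S_j)$ by $p(S_{j_0})$ throughout the block costs $\lesssim N^{-3/4}$.

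With sums over the block, put $A=\sum_j\Delta_jrr^\top\Delta_j$. Then
$$\sum_j(D_j^2-\sigma_j^2)=-\sum_j(r\cdot\Delta_jR)\big(r\cdot\Delta_j(Z+V)\big)+\big(V^\top AV-\operatorname{tr}A\Gamma\big)+\big(\operatorname{tr}A\Gamma-\tilde E\operatorname{tr}A\Gamma\big).$$
Multiply by $p(S_{j_0})$ and apply $\mathbb E$. The first term gives $\lesssim\sqrt N\delta$, by Lemmas 1–3. The second gives $\lesssim(\sum_j\tilde E|\Delta_jr|^4)^{1/2}\lesssim N^{-3/4}$, by (9) and (11). The third gives $\lesssim\delta$, by (10). ∎

*Proof of Theorem 2.* Part (i) is in Lemma 2. For (ii), put $\phi_k=\mathbb Ep(S_k)$. By Taylor's formula, Lemma 1 and (11),
$$\big|\phi_{k+1}-\phi_k-\mathbb E[p'(S_k)D_k]-\tfrac12\mathbb E[p''(S_k)D_k^2]\big|\lesssim N^{-3/2}.$$
Also $\|p''(S_k)+\omega^2p(S_k)\|_2\lesssim\delta$, by (5). Put $\beta_j=\omega^2\sigma_j^2/2$, which lies in $[0,1]$ when $c$ is large. Summing over the steps and using Lemmas 6 and 7, we obtain
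$$\phi_k=1-\sum_{j<k}\beta_j\phi_j+\eta_k,\qquad |\eta_k|\lesssim N^{-1/4}.$$

Let $g_k=\phi_k-\eta_k-\prod_{j<k}(1-\beta_j)$. Then $g_0=0$ and $g_{k+1}=(1-\beta_k)g_k-\beta_k\eta_k$, so $|g_N|\le\max_k|\eta_k|$. The full product differs from $e^{-\omega^2\sigma^2/2}$ by at most $\sum_j\beta_j^2\lesssim1/N$. Together with Lemma 5, this shows that
$$E\big|\tilde Ep(r\cdot Z)-e^{-\omega^2\sigma^2/2}\big|\lesssim N^{-1/4}.$$

For fixed $Z$, (5) gives the following univariate polynomial inequality in $w\cdot Z$:
$$|p(w\cdot Z)-e^{\mathrm i\omega u\cdot Z}p(r\cdot Z)|^2\le2e_0(w\cdot Z)^2+2e_0(r\cdot Z)^2.$$
By Lemma 1, applying $\mathbb E$ to the right side gives at most $4\delta^2$. The total error is thus $\lesssim N^{-1/4}$. For large $c$ this is at most $T^{-2}\le\varepsilon/T$. ∎

**The Tester-Learner**

**Lemma 8.** *Each search visits $d^{\mathrm{poly}(1/\delta)}$ nodes. It succeeds if some unit vector $w^*$ has $F_\theta(w^*)\le\nu$.*

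*Proof.* The matrix $\rho$ is positive semidefinite with trace one, so its entropy $\mathcal S(\rho)$ lies in $[0,2\log(d+1)]$. Let $\rho$ be the maximizer at a node that branches, and let $\rho'$ come from a child.

The pseudo-expectation of $(\bar w^\top A\bar w-\beta)^2$ is $\operatorname{tr}[\rho\,(A-\beta I)^{\otimes2}]$. It exceeds $\delta_0^2$ at $\rho$ and is at most $\delta_0^2/2$ at $\rho'$. Hence $\|\rho-\rho'\|_{\mathrm{tr}}\ge\delta_0^2/18$.

The midpoint is feasible at the parent. So the quantum Pinsker inequality gives
$$\mathcal S(\rho)\ge\mathcal S\Big(\frac{\rho+\rho'}2\Big)\ge\frac{\mathcal S(\rho)+\mathcal S(\rho')}2+\frac18\|\rho-\rho'\|_{\mathrm{tr}}^2.$$
The depth is therefore $O(\delta^{-4}\log d)$, and each node has $O(1/\delta)$ children.

If a branching node contains evaluation at $w^*$, so does the child whose $\beta$ is nearest to $\bar w^{*\top}A\bar w^*$. The tree is finite, so the search succeeds. ∎

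We now prove the empirical forms of soundness and completeness.

**Lemma 9.** *Suppose that $\operatorname{avg}_jx_jx_j^\top\preceq2\kappa^2I$ and that (1) holds. Then $\nu^*$ exists and $\nu^*\le\widehat{\mathrm{opt}}+10\varepsilon$, where $\widehat{\mathrm{opt}}$ is the least empirical error of a halfspace.*

*Proof.* Take an empirically optimal $(w,\theta)$ with $|w|=1$. At most an $\varepsilon$ fraction of the points have $|w\cdot x_j|\ge b$. Move $\theta$ to the nearest point of $[-b,b]$, which affects only those points. By (2),
$$\operatorname{avg}_j\ell(y_j(w\cdot x_j-\theta))\le\widehat{\mathrm{opt}}+3\varepsilon.$$
Rounding $\theta$ to the grid costs $T^2\tau=\varepsilon$. Replacing $x_j$ by $z_j$ costs $3T^2\tau=3\varepsilon$. Replacing the exponentials by their Taylor polynomials costs $T\delta\le\varepsilon$, by Lemma 1 applied to the empirical law and to evaluation at $w$. So $F_\theta(w)\le\widehat{\mathrm{opt}}+8\varepsilon$, and Lemma 8 applies. ∎

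**Lemma 10.** *Let Assumptions 1 and 2 hold, and let $n=d^{\mathrm{poly}(\kappa\Lambda/\varepsilon)}$ be large enough. With probability at least 0.99, the second-moment test passes, (1) is feasible, and $\hat h$ has empirical error at most $\nu^*+C_1\varepsilon$ for an absolute constant $C_1$.*

*Proof.* Use the coupling to extend the sample to i.i.d. copies $(x_j,y_j,Z_j)$ of $(X,Y,Z)$. By Chebyshev's inequality and the VC theorem, the following hold together with probability at least 0.99.

- $\operatorname{avg}_jx_jx_j^\top\preceq2\kappa^2I$ and $\operatorname{avg}_j(x_j-Z_j)(x_j-Z_j)^\top\preceq5\tau^2I$.
- For each label $y$ and each monomial $Z^\alpha$ of degree at most $M$, the empirical and true means of $1\{Y=y\}Z^\alpha$ differ by at most $\varepsilon(2dT)^{-M}$.
- The empirical and true errors of every halfspace differ by at most $\varepsilon$.

The first two items and the bound $\mathbb E(w\cdot Z)^M\le(s\sqrt M)^M$ show that $(Z_j)$ satisfies (1). Let $(z_j)$ be the solution that the algorithm finds. Let $\tilde E$ be the balanced pseudo-expectation returned at level $\nu^*$, with threshold $\theta$.

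We make four replacements in $\tilde EF_\theta$.

1. Replace $z_j$ by $Z_j$. Convex combinations of the two are tame for the empirical law. By Lemma 1 and Cauchy–Schwarz, the cost is at most $T\cdot2T\cdot6\tau=12\varepsilon$.
2. Replace the sample average by an expectation. By the second item above, this costs at most $\varepsilon$, uniformly in $\tilde E$.
3. Apply Theorem 2(ii) to each frequency, at a total cost of $\varepsilon$.
4. Replace $u\cdot Z$ by $u\cdot X$, at a cost of $2T^2\tau=2\varepsilon$.

Let $S=u\cdot X+\sigma g$, where $g$ is standard normal and independent of $(X,Y)$. We have shown that
$$E\,\ell(Y(S-\theta))\le\nu^*+16\varepsilon.$$

A density bounded by $\kappa$ has variance at least $1/(12\kappa^2)$. So the two assumptions give $(5\kappa)^{-2}I\preceq\Gamma\preceq4\kappa^2I$. Since $|u|^2+\operatorname{tr}\Sigma=1$, either $|u|^2\ge1/2$ or $\sigma^2\ge1/(50\kappa^2)$. In both cases $S$ has density $O(\kappa)$, and hence $P(|S-\theta|\le a)=O(\varepsilon)$. Also $P(|S|>b)\le5\varepsilon^2$. By (2),
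$$P(\operatorname{sign}(S-\theta)\ne Y)\le\nu^*+O(\varepsilon).$$
For some fixed value of $g$, the halfspace $\operatorname{sign}(u\cdot x-\theta+\sigma g)$ satisfies the same bound. Its empirical error is larger by at most $\varepsilon$, and $\hat h$ does at least as well on the sample. ∎

*Proof of Theorem 1.* The running time follows from Lemma 8, since every convex program has size $\mathrm{poly}(n,d^M)$. If the algorithm accepts, Lemma 9 shows that $\hat h$ has empirical error at most $\widehat{\mathrm{opt}}+(10+C_1)\varepsilon$. The VC theorem, which holds for every distribution, then gives (i). Part (ii) is Lemma 10. ∎

*Proof of Corollary 1.* In both cases $X$ is an invertible affine image of an isotropic vector $X^\circ$ that satisfies Assumption 1 with some $\kappa'=\mathrm{poly}(\kappa\Lambda)$.

- In case (a), the covariance of the given vector lies between $I/(12\kappa^2)$ and $\Lambda I$. So $X^\circ$ is $12\kappa^2\Lambda$-Poincaré, which also bounds its fourth moments. Its unit projections have densities at most $\kappa\sqrt\Lambda$.
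- In case (b), the unit projections have fourth moments at most $4\kappa^4$. They have densities at most $\sqrt2\kappa$ (Rudelson and Vershynin, 2015).

Compute $\tau$ from $3\kappa'$ and $\varepsilon$. In each direction, $X^\circ$ is within $L^2$ distance $\tau/4$ of a centered $\mathrm{poly}(\kappa\Lambda/\varepsilon)$-Poincaré vector $V^\circ$. In case (a) take $V^\circ=X^\circ$, and in case (b) use Section 3.

Center and whiten with the empirical mean and covariance of $\mathrm{poly}(d\kappa'/\varepsilon)$ separate examples, rejecting if that covariance is singular. By Chebyshev's inequality, with probability at least 0.99 the result has the form $BX^\circ+x_0$, where $B$ has singular values in $[1/2,2]$ and $|x_0|\le\tau/2$. This vector satisfies Assumption 1 with $3\kappa'$, and Assumption 2 with $V=BV^\circ$.

Invertible affine maps preserve the class of halfspaces, so soundness is unaffected. Theorem 1, with $\varepsilon$ divided by an absolute constant throughout, completes the proof. ∎
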